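\documentclass[a4paper,oneside]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmo}{Theorem}
\theoremstyle{definition}
\newtheorem{exa}[thm]{Examples}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\I}{\mathbf{1}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\uc}{\underline{c}}
\newcommand{\oc}{\overline{c}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}

\title{A recurrence test for pathwise uniqueness\\ of one-dimensional diffusions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Let $\sigma>0$ be a Borel function such that $\sigma$ and $1/\sigma$ are locally bounded. A random time change gives a unique weak solution to the SDE $dX_t=\sigma(X_t)\,dW_t$, and we ask when this solution is strong. We attach to $\sigma$ an electrical network whose vertices are dyadic intervals and whose conductances are the mean square oscillations of $\sigma$. Recurrence of the network implies pathwise uniqueness, and transience of a second explicit network rules out strong solutions. For non-lacunary $\sigma$ the two tests agree and give a necessary and sufficient condition. As applications, we show that the Yamada--Watanabe condition need only be imposed on the $L^2$-modulus of continuity, and that a compact set is removable for pathwise uniqueness if, and only if, it has logarithmic capacity zero.
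\end{abstract}

\section{Introduction}

Engelbert \& Schmidt \cite{es} used random time changes to determine all coefficients for which the SDE
\begin{equation}\label{sde}
 dX_t=\sigma(X_t)\,dW_t,\qquad X_0=x_0,
\end{equation}
driven by a one-dimensional Brownian motion, has a unique weak solution. K\"uhn \cite{kuehn} obtained in a similar way a unique weak solution for symmetric $\alpha$-stable noise, $\alpha\in(0,2]$, and every continuous $\sigma>0$ of at most linear growth. A time change does not tell us whether the solution is a function of the noise, and in general it is not: see Barlow \cite{barlow} for $\alpha=2$ and Bass, Burdzy \& Chen \cite{bbc} for $\alpha<2$. We study this question for $\alpha=2$.

Yamada \& Watanabe \cite{yw} proved pathwise uniqueness for \eqref{sde} if the modulus of continuity $\omega$ of $\sigma$ satisfies $\int_{0+}\omega(r)^{-2}\,dr=\infty$. For $\sigma$ bounded away from zero, pathwise uniqueness also holds if $\sigma$ has finite variation (Nakao \cite{nakao}), has finite quadratic variation (Le Gall \cite{legall}), or belongs to $H^{1/2}$ (Champagnat \& Jabin \cite{cj}). Barlow's counterexamples are H\"older continuous of any prescribed order below $1/2$. There are abstract criteria for strong existence in terms of the Wiener chaos expansion \cite{vk} and the two-point motion \cite{ljr}, but we know of no test which decides the question from the local oscillations of $\sigma$.

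Let $I$ be a bounded open interval, and take the intervals obtained from $I$ by repeated bisection as the vertices of an electrical network. Join neighbouring intervals of equal length by an edge of conductance $1$. Join each interval $Q$ to its two halves by edges of conductance
\begin{equation}\label{upper}
 \oc(Q):=\frac{1}{|Q|^2}\int_Q\int_{-|Q|}^{|Q|}|\sigma(x+s)-\sigma(x)|^2\,ds\,dx .
\end{equation}
Our main result is the following.

\begin{thmo}
Let $\sigma:\R\to(0,\infty)$ be a Borel function such that $\sigma$ and $1/\sigma$ are locally bounded. If the network is recurrent for every $I$, then pathwise uniqueness holds for \eqref{sde}. If $\sigma$ is non-lacunary in the sense of \eqref{nl} below, then this condition is also necessary: if it fails, \eqref{sde} has no strong solution for any $x_0$.
\end{thmo}

The first assertion remains true if a bounded measurable drift is added, cf.\ Theorem~\ref{rec}. The second is a special case of Theorem~\ref{trans}, which applies to all $\sigma$ but uses different conductances. Both reduce questions about \eqref{sde} to classical potential theory. We obtain, for instance, the following.
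\begin{enumerate}
\item Pathwise uniqueness holds if $\int_{0+}\omega(r)^{-2}\,dr=\infty$ for the local \emph{$L^2$-modulus} of continuity, cf.\ Corollary~\ref{l2}. For non-degenerate $\sigma$ this contains all four uniqueness theorems quoted above.
\item The exact threshold can be computed for Weierstrass functions and for multifractal self-affine functions, cf.\ Examples~\ref{ex}.
\item A compact set $E$ has logarithmic capacity zero if, and only if, pathwise uniqueness holds for every $\sigma$ as above which is smooth outside $E$, cf.\ Theorem~\ref{remov}.
\end{enumerate}
Our two tests need not match for coefficients which oscillate only on a sparse set of scales, and we do not claim a characterization for those. The case $\alpha<2$ is not treated.

The proofs rest on an energy inequality. Let $(X,Y)$ be any pair of solutions driven by the same noise. The occupation measure of the pair may be singular, but its distribution function in the second variable has a square integrable derivative in the direction of the noise. This allows us to control the errors of Yamada--Watanabe type test functions in $L^2$ rather than pointwise. The inequality is in the spirit of the duality estimate of Pierre \& Schmitt \cite{ps}. Testing with a potential together with a flow is familiar from non-reversible capacities \cite{gl}, and perturbing the noise by an independent copy is a standard device in the theory of noise stability \cite{tsi}. The final step of the uniqueness proof is Le Gall's local time argument \cite{legall}.

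Section~\ref{pre} collects notation and facts about networks. The energy inequality is proved in Section~\ref{occ} and the two tests in Section~\ref{main}. Section~\ref{app} contains the applications.

\section{Preliminaries}\label{pre}

We call a Borel function $\sigma:\R\to(0,\infty)$ \emph{admissible} if $\sigma$ and $1/\sigma$ are locally bounded. For admissible $\sigma$, equation \eqref{sde} has a non-exploding weak solution which is unique in law \cite{es}. By Girsanov's theorem, uniqueness in law persists if a bounded Borel drift is added. \emph{Pathwise uniqueness} holds if any two solutions with the same Brownian motion and the same starting point coincide. It implies the existence of a \emph{strong solution}, i.\,e.\ a solution $X=S(W)$ with $S$ measurable and non-anticipating \cite{yw}. The letters $c,C$ without argument denote positive constants which may change from line to line.

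For an interval $J$ we write $KJ$ for the concentric interval of length $K|J|$. Given a bounded open interval $I$, let $\D_n$ be its partition into $2^n$ intervals of equal length, closed on the left except for the first, and set $\D:=\bigcup_{n\ge0}\D_n$. For a bounded function $c:\D\to[0,\infty)$ the \emph{network} $\N(I,c)$ is defined by the energy
\[
 \En_c(u):=\sum_{Q\sim Q'}(u(Q)-u(Q'))^2+\sum_{Q\in\D}\ \sum_{Q'\text{ half of }Q}c(Q)\,(u(Q)-u(Q'))^2,
\]
where the first sum runs over pairs of neighbours of equal length. The network is \emph{recurrent} if for all $m$ and $\eps>0$ there is a finitely supported $u$ with $u=1$ on $\D_0\cup\dots\cup\D_m$ and $\En_c(u)<\eps$. Otherwise it is \emph{transient}. For connected networks these are the usual notions, see \cite[Chapter 2]{lp}. If $c\le Cc'$ on all but finitely many levels and $\N(I,c')$ is recurrent, then so is $\N(I,c)$. We use the convention $0/0=0$.

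\begin{lem}\label{net}
\begin{enumerate}
\item If $\sum_{n\ge m}\big(\sum_{Q\in\D_n}c(Q)\big)^{-1}=\infty$ for all $m$, then $\N(I,c)$ is recurrent.
\item If $\sum_{n\ge m}\sum_{Q\in\D_n}\mu(Q)^2/c(Q)<\infty$ for some $m$ and some probability measure $\mu$ on $I$, then $\N(I,c)$ is transient.
\item If $\N(I,c)$ is transient, then there are $m$ and real numbers $\mu(Q)$ such that $\sum_{Q\in\D_n}\mu(Q)=1$ for $n\ge m$ and
\begin{equation}\label{flow}
 \sum_{n\ge m}\bigg(\sum_{Q\in\D_n}\frac{\mu(Q)^2}{c(Q)}+2^n\|M_{n+1}-M_n\|_{L^2(\R)}^2\bigg)<\infty .
\end{equation}
Here $M_n:=\sum_{Q\in\D_n}\mu(Q)\I_{[x_Q,\infty)}$, and $x_Q$ is the left endpoint of $Q$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) is the Nash-Williams criterion. By T.~Lyons' theorem \cite{lyons}, the network is transient if, and only if, for some $m$ there is a unit flow of finite energy from $\D_0\cup\dots\cup\D_m$ to infinity. For (ii), send the current $\mu(Q')$ from each $Q$ to each of its halves $Q'$.

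For (iii), take such a flow and let $\mu(Q)$ be the total current from $Q$ to its halves. Then $\sum\mu(Q)^2/c(Q)<\infty$, and so $\sum\mu(Q)^2<\infty$. Let $Q'$ be the right half of $Q\in\D_n$. By Kirchhoff's law, $M_n-M_{n+1}$ equals on $Q'$ the current from $Q'$ to its right neighbour (zero if there is none). On the left half of $Q$ it differs from this value by $\mu(Q')$. This gives \eqref{flow}.
\end{proof}

For an interval $J$ and $r>0$ put
\[
 \osc(J,r)^2:=\frac{1}{|J|\,r}\int_J\int_{-r}^r|\sigma(x+s)-\sigma(x)|^2\,ds\,dx,
 \qquad
 \beta(J)^2:=\min_{A\text{ affine}}\frac1{|J|}\int_J|\sigma-A|^2\,dx .
\]
The \emph{upper conductances} \eqref{upper} are $\oc(Q)=\osc(Q,|Q|)^2$. For $K\ge2$ we define the \emph{lower conductances} by
\begin{equation}\label{lower}
 \uc_K(Q):=\sup\bigg\{\beta(J)^2;\ J\subseteq KQ\cap 2I,\ \ |J|\ge\frac{|Q|}{K},\ \ \osc\Big(J,\frac{|Q|}{K}\Big)\le\frac{\beta(J)}{4\sqrt\Lambda}\bigg\},
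\end{equation}
where $\Lambda:=\sup_{3I}\sigma/\inf_{3I}\sigma$ and $\sup\emptyset:=0$. Thus $\uc_K$ records those oscillations of $\sigma$ at scale $|Q|$ which are not dominated by finer ones. Affine changes of the space variable and multiplication of $\sigma$ by a constant affect neither the properties of \eqref{sde} considered here nor the type of these networks.

\section{The occupation measure of a pair of solutions}\label{occ}

Let $\sigma$ be admissible. Fix a bounded open interval $D$, a point $x_0\in D$ and $\rho\in(0,1]$. Write $D_1$ and $D_2$ for the open $1$- and $2$-neighbourhoods of $D$, and set $\Sigma:=D\times D_1$ and $\sigma^*:=\sigma\I_{D_2}$. Let $W,\tilde W$ be Brownian motions in a common filtration with $\langle W,\tilde W\rangle_t=\rho t$. We consider processes with $X_0=Y_0=x_0$ which satisfy
\begin{equation}\label{pair}
 dX_t=\sigma(X_t)\,dW_t,\qquad dY_t=\sigma^*(Y_t)\,d\tilde W_t+v_t\,dt
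\end{equation}
up to the exit time $\tau$ of $X$ from $D$. Here $v$ is bounded and progressively measurable. Note that $\E\tau<\infty$. Define a finite measure $\pi$ on $D\times\R$ by
\[
 \int\phi\,d\pi:=\E\int_0^\tau\phi(X_t,Y_t)\,\sigma(X_t)^2\,dt .
\]
Its first marginal is $G(x)\,dx$, where $G$ vanishes on $\partial D$ and $G''=-2\delta_{x_0}$. By the occupation times formula, its second marginal is absolutely continuous on $D_2$. Put
\[
 \kappa(x,y):=\frac{\sigma^*(y)}{\sigma(x)},\qquad \X:=\partial_x+\rho\kappa\,\partial_y .
\]

\begin{lem}\label{energy}
There is a function $e\in L^2(\Sigma)$ with $\|e\|_2\le C$ such that
\begin{equation}\label{e}
 \int\X\Psi\,d\pi=-\iint_\Sigma e\,\Psi_y\,dx\,dy
\end{equation}
for all smooth $\Psi$ on $\overline D\times\R$ which satisfy $\Psi=0$ for $y\le\inf D_1$ and $\Psi_y=0$ for $y\ge\sup D_1$. If $\rho<1$, then $\pi$ has a density on $\Sigma$, and $(1-\rho)\|\pi\|_{L^2(\Sigma)}^2\le C$. The constant depends only on $D$, on the bounds for $\sigma$ on $D_2$, and on the bound for $v$.
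\end{lem}

\begin{proof}
Write $\pi(dx,dy)=dx\,\pi_x(dy)$ with $\pi_x(\R)=G(x)$. There is a bounded function $w$ such that $\E\int_0^\tau\phi(X_t,Y_t)v_t\,dt=\int\phi w\,d\pi$. Let $\varphi_\delta$ be a mollifier supported in $(-\delta,\delta)$, $\delta<1$. Convolving in the second variable only, set
\[
 n_0:=\varphi_\delta*\pi_x,\quad n_1:=\varphi_\delta*(\rho\kappa\pi_x),\quad n_2:=\varphi_\delta*(\kappa^2\pi_x),\quad n_3:=\varphi_\delta*(w\pi_x),
\]
and $p(x,y):=\int_y^\infty n_0(x,s)\,ds$. These functions and their $y$-derivatives are bounded. Moreover $0\le p\le G$, and $\iint|n_j|\le C$ uniformly in $\delta$.

Fix $y$ and let $R(t):=\int_y^\infty\varphi_\delta(s-t)\,ds$. For $\zeta\in C^2(\overline D)$ vanishing on $\partial D$, It\^o's formula for $\zeta(X_t)R(Y_t)$ gives
\[
 -2\zeta(x_0)R(x_0)=\int_D\big(\zeta''p+2\zeta'n_1-\zeta\,\partial_yn_2+2\zeta n_3\big)\,dx .
\]
This identity determines $p(\cdot,y)$. Hence $p(\cdot,y)$ is the variational solution of the same problem, i.\,e.\ it belongs to $H_0^1(D)$ and
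\[
 \int_D\big(\zeta'(p_x-2n_1)+\zeta\,\partial_yn_2\big)\,dx=2\zeta(x_0)R(x_0)+2\int_D\zeta n_3\,dx\qquad\text{for all }\zeta\in H_0^1(D).
\]
Take $\zeta=p(\cdot,y)$, multiply by a cut-off function $\vartheta\in C_c^\infty(\R)$ with $\vartheta\ge\I_{D_1}$, and integrate in $y$. Since $\int\vartheta p\,\partial_yn_2\,dy=\int(\vartheta n_0n_2-\vartheta'pn_2)\,dy$, we obtain
\[
 \iint\vartheta\,\big(p_x^2-2n_1p_x+n_0n_2\big)\,dx\,dy\le C
\]
uniformly in $\delta$ and $\rho$. By the Cauchy--Schwarz inequality, $n_1^2\le\rho^2n_0n_2$. The bracket is therefore at least $(p_x-n_1)^2+(1-\rho^2)n_0n_2$. As $n_2\ge cn_0$ on $\Sigma$, letting $\delta\to0$ proves the assertion on the density.

Finally, let $e$ be a weak limit point in $L^2(\Sigma)$ of $p_x-n_1$ as $\delta\to0$. Integration by parts in $x$ and then in $y$ gives
\[
 \iint(p_x-n_1)\Psi_y=-\iint(n_0\Psi_x+n_1\Psi_y),
\]
and the right-hand side converges to $-\int\X\Psi\,d\pi$.
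\end{proof}

We will use Lemma~\ref{energy} through the following form of It\^o's formula. It contains only first derivatives, and $h$ is a free parameter.

\begin{lem}\label{ito}
Let $f,h$ be smooth on $\overline D\times\R$. Assume that $f=0$ and $h=h_0(x)$ for $y\le x-1$, and that $f$ is constant and $h_y=0$ for $y\ge x+1$. Then $\Phi(x,y):=\int_{-\infty}^yf(x,s)\,ds$ satisfies
\begin{multline}\label{key}
 2\E\Phi(X_\tau,Y_\tau)-2\Phi(x_0,x_0)-2\E\int_0^\tau f(X_t,Y_t)v_t\,dt\\
 =\int\big(\rho\kappa f_x+\kappa^2f_y-\X h\big)\,d\pi-\iint_\Sigma e\,(f_x+h_y)\,dx\,dy+\int_DG\,h_0'\,dx .
\end{multline}
\end{lem}

\begin{proof}
By It\^o's formula, the left-hand side is the $\pi$-integral of
\[
 \Phi_{xx}+2\rho\kappa f_x+\kappa^2f_y=\X(\Phi_x+h-h_0)+h_0'+\big(\rho\kappa f_x+\kappa^2f_y-\X h\big).
\]
Apply \eqref{e} to $\Psi=\Phi_x+h-h_0$.
\end{proof}

\section{Strong solutions and electrical networks}\label{main}

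We begin with the sufficient condition for pathwise uniqueness.

\begin{thm}\label{rec}
Let $\sigma$ be admissible, and suppose that $\N(I,\oc)$ is recurrent for every bounded open interval $I$. Then pathwise uniqueness holds for
\begin{equation}\label{drift}
 dX_t=\sigma(X_t)\,dW_t+b(t,X_t)\,dt,\qquad X_0=x_0,
\end{equation}
for every bounded Borel function $b$ and every $x_0\in\R$.
\end{thm}

The proof needs potentials whose vertical currents have a fixed sign. They are available once the horizontal variable is made continuous.

\begin{lem}\label{mono}
Let $I=(0,1)$, let $m<N$ be integers and let $a_n:I\to[0,1]$ be Borel functions. Consider
\[
 \En^*(u):=\sum_{n=m}^{N-1}\int_I\big(2^{-n}(u_n')^2+2^na_n(u_n-u_{n+1})^2\big)\,dx
\]
on sequences $(u_n)_{n\in\mathbb Z}\subseteq H^1(I)$ with $u_n=1$ for $n\le m$ and $u_n=0$ for $n\ge N$. There is a minimizer with $u_n\ge u_{n+1}$, and there are bounded functions $i_n\ge0$, independent of $n$ for $n\le m$ and for $n\ge N-1$, such that
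\begin{equation}\label{kirch}
 2^{-n}u_n'(x)=\int_0^x(i_n-i_{n-1})\,ds,\qquad \int_Ii_n\,dx=\min\En^*\qquad\text{for all }n\in\mathbb Z .
\end{equation}
\end{lem}

\begin{proof}
Let $\mathcal K$ be the set of all $d=(d_m,\dots,d_{N-1})\in L^2(I)^{N-m}$ with $d_n\ge0$ and $\sum_nd_n=1$. Given $d$, put $i_n:=2^na_nd_n$. Set $g_n:=2^n(i_n-i_{n-1})$ for $m<n<N$, set $g_m:=g_N:=0$, and define $(Bd)_n:=g_n-g_{n+1}$. The matrix $B$ has bounded entries, its off-diagonal entries are non-positive, and $\sum_n(Bd)_n=0$.

Let $\Delta$ be the Neumann Laplacian on $I$. For large $\lambda$, the compact operator $(\lambda-\Delta)^{-1}(\lambda-B)$ maps the closed, bounded, convex set $\mathcal K$ into itself. By Schauder's theorem there is $d\in\mathcal K$ with $\Delta d=Bd$.

The functions $u_n:=\sum_{j\ge n}d_j$ satisfy $u_n''=g_n$ with Neumann boundary conditions. These are the Euler--Lagrange equations of the convex functional $\En^*$, so $u$ is a minimizer. Extend $i_n$ by $i_m$ for $n<m$ and by $i_{N-1}$ for $n\ge N$. Then the first identity in \eqref{kirch} holds for all $n$, and $x=1$ shows that $\int i_n$ does not depend on $n$. Finally,
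\[
 \En^*(u)=-\sum_{m<n<N}\int u_n(i_n-i_{n-1})+\sum_{m\le n<N}\int i_n(u_n-u_{n+1})=\int i_m. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rec}]
Let $X,Y$ be two solutions of \eqref{drift} with the same Brownian motion. We show that the local time $L^0(Y-X)$ vanishes. This suffices: by Tanaka's formula $X\vee Y$ is then a solution, so it has the same law as $X$ and as $Y$, and hence $X=Y$.

Let $I\ni x_0$ be a bounded open interval. After scaling we may assume that $I=(0,1)$ and $1/\Lambda\le\sigma\le1$ on $(-2,3)$ for some $\Lambda$. Stop $Y$ when it leaves $(-2,3)$, and remove the drift of $X$ up to its exit time $\tau$ from $I$ by Girsanov's theorem. We are then in the setting \eqref{pair} with $D=I$ and $\rho=1$. Since $I$ can be taken arbitrarily large, it is enough to prove $L^0_\tau(Y-X)=0$ in this setting.

\emph{Step 1: potentials of small energy.} Put $a_n(x):=2^n\int_0^{2^{-n}}|\sigma(x+s)-\sigma(x)|^2\,ds$. Then $a_n\le1$ and $2^n\int_Qa_n\le\oc(Q)$ for $Q\in\D_n$. Given a finitely supported $u$ on $\D$ with $u=1$ on $\D_0\cup\dots\cup\D_m$, let $u_n$ interpolate the values $u(Q)$, $Q\in\D_n$, linearly between the midpoints, and let it be constant near the ends of $I$. Then $2^{-n}\int(u_n')^2$ is the horizontal energy of $u$ on level $n$. On a half $Q'$ of $Q\in\D_n$, the difference $|u_n-u_{n+1}|$ is bounded by $|u(Q)-u(Q')|$ plus the differences of $u$ along the horizontal edges at $Q$ and $Q'$. Hence $\En^*((u_n))\le C\En_{\oc}(u)$.

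By recurrence, for every $m\ge1$ there is $N>m$ such that $\gamma:=\min\En^*\le1/m$. From now on, $u_n$ and $i_n$ denote the functions from Lemma~\ref{mono}.

\emph{Step 2: the test functions.} Let $F$ be a function with $F'=1/\sigma$ on $(-2,3)$ and $F'=1$ elsewhere, and put $z:=F(y)-F(x)$. Then $|y-x|\le|z|\le\Lambda|y-x|$, and $\X z=0$ for $y\in(-2,3)$. Define
\[
 V_n(x):=\int_0^x(i_{n-2}+i_{n-1}+i_n+i_{n+1})\,ds .
\]
This does not depend on $n$ for $n\le m-1$ or for $n\ge N+1$. Fix a smooth increasing function $\theta$ with $\theta=0$ on $(-\infty,\frac12]$ and $\theta=1$ on $[1,\infty)$. On the layer $2^{-n-1}\le z\le2^{-n}$, $n\in\mathbb Z$, set
\[
 U(x,z):=u_{n+1}+\theta(2^nz)(u_n-u_{n+1}),\qquad V(x,z):=V_{n+1}+\theta(2^nz)(V_n-V_{n+1}),
\]
and set $U:=0$, $V:=V_{N+1}$ for $z\le0$. Below, subscripts on $U$ and $V$ denote derivatives in the variables $(x,z)$. We choose
\[
 f:=U,\qquad h:=U+(y-x)U_x+2V,\qquad h_0=2V_{N+1}.
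\]

Formula \eqref{key} holds for this pair. Indeed, $f$ and $h$ are smooth functions of $x$, $y$, $F(y)$ and finitely many Lipschitz functions of $x$. If we mollify these Lipschitz functions and $F$, we get pairs as in Lemma~\ref{ito} which converge uniformly. Their derivatives converge boundedly, and they do so both Lebesgue-a.e.\ and $\pi$-a.e., because the marginals of $\pi$ are absolutely continuous on $(-2,3)$ and nothing depends on $y$ for $|y-x|\ge1$.

\emph{Step 3: estimates.} Since $\X z=0$ and $\X(y-x)=\kappa-1$, we have
\[
 \kappa f_x+\kappa^2f_y-\X h=\kappa\X f-\X h=-(y-x)U_{xx}-2V_x .
\]
On the $n$-th layer, \eqref{kirch} and $i_j\ge0$ give
\[
 |(y-x)U_{xx}|\le2^{-n}\max\{|u_n''|,|u_{n+1}''|\}\le2(i_{n-1}+i_n+i_{n+1})\le2V_x .
\]
For $z\le0$ we have $U=0$ and $V_x\ge0$. Thus the $\pi$-integral in \eqref{key} is non-positive. Next,
\[
 f_x+h_y=2U_x+\frac{(y-x)U_{xz}+2V_z}{\sigma(y)}+U_z\Big(\frac1{\sigma(y)}-\frac1{\sigma(x)}\Big).
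\]
By \eqref{kirch}, $V_{n+1}-V_n=\sum_{j=n-1}^{n+2}2^{-j}u_j'$. On the $n$-th layer, the first two terms are therefore bounded by $C\sum_{j=n-1}^{n+2}|u_j'|$. The square of the last term, integrated in $y$ over this layer, is at most $C2^na_n(u_n-u_{n+1})^2$. Summing over $n$ yields $\|f_x+h_y\|_2^2\le C\gamma$. Moreover, $\int Gh_0'\le C\gamma$.

We have $0\le f\le1$, with $f=0$ for $y\le x$ and $f=1$ for $y\ge x+2^{-m}$. So \eqref{key} and Lemma~\ref{energy} give
\[
 \E(Y_\tau-X_\tau)^+-\E\int_0^\tau f(X_t,Y_t)v_t\,dt\le2^{-m}+C\sqrt\gamma+C\gamma .
\]
As $m\to\infty$, the right-hand side tends to $0$ and $f\to\I_{\{y>x\}}$. By Tanaka's formula the left-hand side converges to $\frac12\E L^0_\tau(Y-X)$.
\end{proof}

We turn to the converse.

\begin{thm}\label{trans}
Let $\sigma$ be admissible. If $\N(I,\uc_K)$ is transient for some bounded open interval $I$ and some $K\ge2$, then \eqref{sde} has no strong solution for any $x_0\in\R$. In particular, pathwise uniqueness fails.
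\end{thm}

In Theorem~\ref{rec} we solved the inequality $\kappa\X f\le\X h$. For Theorem~\ref{trans} we solve the corresponding equation. If $f$ and $h$ were smooth, the equation would force $h-f$ to be constant on the diagonal, where $\kappa=1$. The next lemma shows that the existence of a strong solution extends this conclusion, in a weak form, to Sobolev functions.

\begin{lem}\label{trace}
Suppose that \eqref{sde} has a strong solution, and let $D\ni x_0$, $G$ and $\kappa$ be as in Section~\ref{occ}. Let $f,h\in H^1(D\times\R)$ vanish for $|y-x|\ge\frac12$, and let $f$ vanish near $\partial D\times\R$. If
\begin{equation}\label{cr}
 \kappa(f_x+\kappa f_y)=h_x+\kappa h_y\qquad\text{a.e.},
\end{equation}
then the traces on the diagonal satisfy $\int_DG'(x)\,(h-f)(x,x)\,dx=0$.
\end{lem}

\begin{proof}
Let $X=S(W)$, let $W'$ be an independent Brownian motion, and put $\tilde W:=\rho W+\sqrt{1-\rho^2}\,W'$ for $\rho<1$. Let $Y$ be the process $S(\tilde W)$, stopped on leaving $D_2$. Then \eqref{pair} holds with $v=0$. We write $\pi_\rho$ and $e_\rho$ for the objects from Section~\ref{occ}.

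Since $\pi_\rho$ has a density in $L^2(\Sigma)$, formula \eqref{key} extends to $f,h$ by approximation in $H^1$. Here $h_0=0$ and $\Phi(X_\tau,Y_\tau)=0$. Using \eqref{cr} and Lemma~\ref{energy}, we obtain
\begin{equation}\label{limit}
 \iint_\Sigma e_\rho(f_x+h_y)-2\Phi(x_0,x_0)=(1-\rho)\int\kappa(h_y-f_x)\,d\pi_\rho=O\big(\sqrt{1-\rho}\,\big).
\end{equation}

As $\rho\to1$, we have $H(\tilde W)\to H(W)$ in probability for every measurable map $H$ into a separable metric space. This follows from Lusin's theorem, since $\tilde W$ and $W$ have the same law. In particular $Y_t\to X_t$ and $\sigma^*(Y_t)\to\sigma(X_t)$ in probability on $\{t<\tau\}$. For $\Psi$ as in Lemma~\ref{energy}, dominated convergence gives
\[
 \int\X\Psi\,d\pi_\rho\longrightarrow\int_DG(x)\,(\Psi_x+\Psi_y)(x,x)\,dx=-\int_DG'(x)\Psi(x,x)\,dx .
\]
As $e_\rho$ is bounded in $L^2(\Sigma)$, it converges weakly to $G'(x)\I_{\{y<x\}}$. So \eqref{limit} yields
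\[
 \iint_{y<x}G'(x)\,(f_x+h_y)\,dy\,dx=2\Phi(x_0,x_0).
\]
On the other hand, $G''=-2\delta_{x_0}$ implies
\[
 2\Phi(x_0,x_0)=\int_DG'(x)\frac{d}{dx}\Phi(x,x)\,dx=\iint_{y<x}G'f_x\,dy\,dx+\int_DG'(x)f(x,x)\,dx .
\]
Subtracting the two identities proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{trans}]
After scaling, $I=(0,1)$ and $1/\Lambda\le\sigma\le1$ on $3I$. Take $\mu(Q)$ and $M_n$ from Lemma~\ref{net}(iii) for $c=\uc_K$. By \eqref{flow}, $M_n$ converges in $L^2_{\rm loc}$ to a function $M$ which equals $0$ to the left of $I$ and $1$ to the right of $I$. Let $D:=(x_0-L,x_0+L)$, so that $G(x)=L-|x-x_0|$. We fix $L$ so large that $3I\subseteq D$ and
\[
 \int_DG'M\,dx=\int_IG'M\,dx-G(1)\ne0 .
\]
By Lemma~\ref{trace} it suffices to construct $f,h$ as in that lemma, with traces $0$ and $M$ on the diagonal.

Let $F'=1/\sigma$. We use the locally bi-Lipschitz coordinates $(x,z)$, where $z=F(y)-F(x)$, and write $y=y_z(x)$. Then $\partial_zy_z=\sigma(y_z)$ and $\partial_xy_z=\kappa$ a.e., and \eqref{cr} becomes
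\begin{equation}\label{cr2}
 \partial_xh=\partial_xy_z\cdot\partial_xf .
\end{equation}
Put $r_n:=2^{-n}/K$ and $Z_n:=\{z;\ r_n/4\le|z|\le r_n\}$. Increasing $m$ if necessary, we may assume that $x\in D$ and $|z|\le r_m$ imply $|y_z(x)-x|<\frac12$. Constants may depend on $K$ and $\Lambda$.

\emph{Step 1: one interval.} Let $Q\in\D_n$, $n\ge m$, with $\mu(Q)\ne0$, and write $r=r_n$. Choose $J$ as in \eqref{lower} such that $\beta:=\beta(J)$ satisfies $\beta^2\ge\uc_K(Q)/2>0$. Note that $r\le|J|\le K^2r$ and $\beta\le1$. Let $g:=(\sigma-A)\I_J$, where $A$ is the best affine approximation of $\sigma$ on $J$. Then $g$ is orthogonal to the affine functions, and $\int\sigma g=\|g\|_2^2=|J|\beta^2$. Hence there is a $C^1$-function $\psi$, supported in $\overline J$, with $\psi''=-g$, and
\[
 |\psi'|\le Cr\beta,\qquad|\psi|\le Cr^2\beta .
\]
For $|z|\le r$ define
\[
 H(x,z):=\int_{-\infty}^x\partial_sy_z(s)\,\psi'(s)\,ds=\psi(x)+(y_z(x)-x)\psi'(x)+\int_{-\infty}^x(y_z(s)-s)g(s)\,ds .
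\]
These two expressions show that $|H|\le Cr^2\beta$ and $|\nabla H|\le Cr\beta$. To the left of $J$ we have $H=0$, and to the right of $J$ we have $H=q(z):=\int(y_z(s)-s)g(s)\,ds$. Now $q(0)=0$ and $q'(z)=\|g\|_2^2+\eps(z)$, where $\eps(z):=\int(\sigma(y_z(s))-\sigma(s))g(s)\,ds$. By the Cauchy--Schwarz inequality and the last condition in \eqref{lower},
\[
 \int_{-r}^r\eps(z)^2\,dz\le\|g\|_2^2\cdot\Lambda r|J|\osc(J,r)^2\le\frac{r}{16}\|g\|_2^4 .
\]
Consequently,
\[
 |q(z)|\ge\tfrac12|z|\,\|g\|_2^2\ge cr^2\beta^2\quad\text{for }z\in Z_n,\qquad\int_{Z_n}q'(z)^2\,dz\le Cr^3\beta^4 .
\]
The functions $f_Q:=\psi(x)/q(z)$ and $h_Q:=H(x,z)/q(z)$ solve \eqref{cr2} on $\R\times Z_n$. Both $f_Q$ and $h_Q-\I_{[x_Q,\infty)}(x)$ vanish for $x$ outside the closure of $KQ$. The above bounds give, with norms in $L^2(\R\times Z_n)$,
\begin{equation}\label{block}
 \|\nabla f_Q\|^2+\|\nabla h_Q\|^2+r^{-2}\|f_Q\|^2+r^{-2}\|h_Q-\I_{[x_Q,\infty)}\|^2\le\frac{C}{\beta^2}.
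\end{equation}

\emph{Step 2: superposition.} Set $f_n:=\sum_{Q\in\D_n}\mu(Q)f_Q$ and $h_n:=\sum_{Q\in\D_n}\mu(Q)h_Q$. The intervals $KQ$, $Q\in\D_n$, have bounded overlap, so \eqref{block} implies
\begin{equation}\label{level}
 \|\nabla f_n\|^2+\|\nabla h_n\|^2+r_n^{-2}\|f_n\|^2+r_n^{-2}\|h_n-M_n\|^2\le C\sum_{Q\in\D_n}\frac{\mu(Q)^2}{\uc_K(Q)} .
\end{equation}
With $\theta$ as in the proof of Theorem~\ref{rec}, the function $\chi_n(z):=\theta(|z|/r_{n+1})-\theta(|z|/r_n)$ is supported in $Z_n$. Define
\[
 f:=\sum_{n\ge m}\chi_n(z)f_n,\qquad h:=\sum_{n\ge m}\chi_n(z)h_n .
\]
Since the weights depend only on $z$, this pair solves \eqref{cr2}. On $Z_n\cap Z_{n+1}$ only $\chi_n$ and $\chi_{n+1}$ contribute, and their sum is $1$. Differentiating the weights thus produces the terms $\chi_n'(f_n-f_{n+1})$ and $\chi_n'(h_n-h_{n+1})$, together with one bounded term on the outermost layer. Since $|\chi_n'|\le C/r_n$, it follows from \eqref{level} and \eqref{flow} that $f$ and $h$ belong to $H^1$ on $D\times\{z>0\}$ and on $D\times\{z<0\}$. By \eqref{level}, their traces on $\{z=0\}$ are $0$ and $M$ from both sides. Hence $f,h\in H^1(D\times\R)$, and they have all the required properties.
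\end{proof}

\section{Applications}\label{app}

We first derive an integral test. We then describe a class of coefficients for which Theorems~\ref{rec} and~\ref{trans} match, and finally determine the removable sets.

\begin{cor}\label{l2}
Let $\sigma$ be admissible, and put $\omega_I(r):=\sup_{|s|\le r}\|\sigma(\cdot+s)-\sigma\|_{L^2(I)}$. If
\[
 \int_{0+}\frac{dr}{\omega_I(r)^2}=\infty
\]
for every bounded interval $I$, then pathwise uniqueness holds for \eqref{drift} for every bounded Borel function $b$.
\end{cor}

\begin{proof}
With $r_n:=2^{-n}|I|$ we have $\sum_{Q\in\D_n}\oc(Q)\le2\omega_I(r_n)^2/r_n$. As $\omega_I$ is increasing, Lemma~\ref{net}(i) shows that $\N(I,\oc)$ is recurrent. Apply Theorem~\ref{rec}.
\end{proof}

The Yamada--Watanabe condition implies that of Corollary~\ref{l2}. The conditions of Nakao, Le Gall and Champagnat--Jabin each imply $\omega_I(r)^2\le Cr$, i.\,e.\ that $\sigma$ is locally in the Besov space $B^{1/2}_{2,\infty}$. The function $\sigma(x)=2+\sin\log|x|$, with $\sigma(0)=2$, is locally in this space but satisfies none of the four earlier conditions.

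We call a continuous function $\sigma>0$ \emph{non-lacunary} if for every bounded interval $I$ there are $C,\delta>0$ such that
\begin{equation}\label{nl}
 |\sigma(x)-\sigma(y)|\le C\,\beta(3J)\Big(\frac{|x-y|}{|J|}\Big)^\delta,\qquad x,y\in5J,
\end{equation}
for all sufficiently short intervals $J\subseteq I$ on which $\sigma$ is not constant. In words, a rescaled H\"older norm of $\sigma$ is controlled by its distance from the affine functions. The size of the oscillation may vary widely from place to place.

\begin{thm}\label{iff}
Let $\sigma$ be non-lacunary, and put $c_\infty(Q):=\sup_{x,y\in3Q}|\sigma(x)-\sigma(y)|^2$. The following statements are equivalent.
\begin{enumerate}
\item Pathwise uniqueness holds for \eqref{sde}.
\item Equation \eqref{sde} has a strong solution for some $x_0$.
\item $\N(I,c_\infty)$ is recurrent for every bounded open interval $I$.
\item $\N(I,\oc)$ is recurrent for every bounded open interval $I$.
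\end{enumerate}
\end{thm}

\begin{proof}
Since $\oc\le2c_\infty$, we have (iii)$\Rightarrow$(iv). Theorem~\ref{rec} gives (iv)$\Rightarrow$(i), and (i)$\Rightarrow$(ii) was noted in Section~\ref{pre}.

For (ii)$\Rightarrow$(iii), let $Q\in\D$ be short with $c_\infty(Q)>0$. Applying \eqref{nl} to $J=3Q$ gives
\[
 c_\infty(Q)\le C\beta(9Q)^2,\qquad\osc(9Q,|Q|/K)\le CK^{-\delta}\beta(9Q).
\]
For large $K$, the interval $9Q$ is therefore allowed in \eqref{lower}. Hence $c_\infty\le C\uc_K$ on all but finitely many levels, and Theorem~\ref{trans} applies.
\end{proof}

\begin{exa}\label{ex}
(i) \emph{Weierstrass functions.} Let $a_n>0$ satisfy
\[
 \tfrac12<\liminf_{n\to\infty}\frac{a_{n+1}}{a_n}\le\limsup_{n\to\infty}\frac{a_{n+1}}{a_n}<1,
\]
and let $\sigma(x):=a_0+\sum_{n\ge1}a_n\cos(2^nx)$ with $a_0>\sum_{n\ge1}a_n$. Then \eqref{sde} has a strong solution if, and only if,
\[
 \sum_{n\ge1}2^{-n}a_n^{-2}=\infty .
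\]
For $a_n=2^{-n/2}n^\gamma$ this means $\gamma\le\frac12$. In this family the condition of Corollary~\ref{l2} is thus also necessary.

To see this, note that $|\sigma(x)-\sigma(y)|\le Ca_n$ for $|x-y|\le2^{-n}$. Fix $\varphi\in C_c^\infty(0,1)$ with $\int\varphi=1$. Let $J$ have left endpoint $x_J$ and satisfy $L\le2^n|J|<2L$, and put $\phi(x):=|J|^{-1}\varphi((x-x_J)/|J|)e^{-i2^nx}$. The decay of the Fourier transform of $\varphi$ gives
\[
 C\beta(J)\ge4^{-n}\Big|\int\sigma\phi''\,dx\Big|\ge\frac{a_n}2-\frac{C}{L^2}\sum_{k\ge1}a_k\min\{1,4^{k-n}\}\ge\frac{a_n}4
\]
for a large fixed $L$. So \eqref{nl} holds, and $c_\infty(Q)\asymp a_n^2$ for $|Q|\asymp2^{-n}$. Now use Lemma~\ref{net}(i), and Lemma~\ref{net}(ii) with normalized Lebesgue measure.

(ii) \emph{Self-affine functions.} For $a\in(\frac12,1)$, Okamoto's function \cite{oka} is the continuous function $O_a:[0,1]\to[0,1]$ with
\[
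 O_a\Big(\frac{j+x}{3}\Big)=t_j+d_jO_a(x),\quad j=0,1,2,\qquad d=(a,1-2a,a),\quad t=(0,a,1-a).
\]
Extend it to an even function of period $2$, and put $\sigma:=1+O_a$. Then \eqref{sde} has a strong solution if, and only if, $a\le\frac23$.

Indeed, on a triadic interval $P$ of generation $k$ the function $\sigma$ is a copy of $O_a$, scaled vertically by a product $d_P$ of $k$ of the numbers $|d_j|$. Since $d_0=d_2$, neighbouring intervals have comparable factors. As $O_a$ is H\"older continuous and not affine, \eqref{nl} holds, and $c_\infty(Q)\asymp d_P^2$ if $Q$ meets $P$ and $|Q|\asymp|P|$. Let $s:=\sum_jd_j^2$. Then $\sum_Pd_P^2=s^k$, where the sum is over generation $k$ in $[0,1]$. If $s\le1$, which means $a\le\frac23$, Lemma~\ref{net}(i) gives recurrence. If $s>1$, Lemma~\ref{net}(ii) with $\mu(P):=d_P^2s^{-k}$ gives transience.
\end{exa}

Our last result characterizes the sets on which no regularity of $\sigma$ is needed. The link between logarithmic capacity and dyadic trees which it uses is well known, see \cite{bp}.

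\begin{thm}\label{remov}
For a compact set $E\subseteq\R$ the following statements are equivalent.
\begin{enumerate}
\item $E$ has logarithmic capacity zero.
\item Pathwise uniqueness holds for \eqref{sde} whenever $\sigma$ is admissible and locally H\"older continuous of order $\frac12$ on $\R\setminus E$.
\item Equation \eqref{sde} has a strong solution whenever $\sigma:\R\to[1,9]$ is continuous and is smooth on $\R\setminus E$.
\end{enumerate}
\end{thm}

\begin{proof}
(i)$\Rightarrow$(ii). We show that $\N(I,\oc)$ is recurrent, and we may assume $|I|=1$. A compact subset of the plane has logarithmic capacity zero exactly when it has $H^1$-capacity zero, see \cite{ah}. So for $\eps>0$ there is $w\in C_c^\infty(\R^2)$ with $0\le w\le1$, $w=1$ near $E\times\{0\}$ and $\|w\|_{H^1}\le\eps$.

Let $w(Q)$ be the mean of $w$ over the square $Q\times(|Q|,2|Q|)$. Then $w(Q)\le\eps/|Q|$. By Poincar\'e's inequality, the sum of $(w(Q)-w(Q'))^2$ over all edges of the network is at most $C\eps^2$. Short intervals with $w(Q)\ne1$ stay at a positive distance from $E$, so $\oc(Q)\le C_\eps|Q|$ whenever $w(Q)\neq 1$. Hence
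\[
 u(Q):=(1-w(Q))\,(1-n/N)^+,\qquad Q\in\D_n,
\]
satisfies $\En_{\oc}(u)\le C\eps^2+C_\eps/N$. Given $m$, we have $u\ge\frac12$ on $\D_0\cup\dots\cup\D_m$ for small $\eps$ and large $N$. The functions $\min\{2u,1\}$ prove recurrence, and Theorem~\ref{rec} applies.

(ii)$\Rightarrow$(iii) is clear.

(iii)$\Rightarrow$(i). Suppose that $E$ has positive capacity. After scaling, $E\subseteq I=(0,1)$. There is a probability measure $\mu$ on $E$ of finite logarithmic energy, and so
\[
 \sum_{Q\in\D}\mu(Q)^2\le\iint\Big(1+\log_2\frac1{|x-y|}\Big)\,\mu(dx)\,\mu(dy)<\infty .
\]
Let $N=2^k\ge16$ be large, and set $\mathcal P_j:=\{P\in\D_{kj};\ \mu(P)>0\}$. Put $\eps_j:=2^{-l}$ for $j_l\le j<j_{l+1}$, where $0=j_0<j_1<\dots$ grow so fast that $\sum_j\eps_j^{-2}\sum_{P\in\mathcal P_j}\mu(P)^2<\infty$. Define amplitudes by $\lambda(I):=1$ and, for $P'\in\mathcal P_{j+1}$ contained in $P\in\mathcal P_j$,
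\[
 \lambda(P')^2:=\min\Big\{\eps_{j+1}^2,\ \lambda(P)^2\max\Big\{N^{-1/2},\,N^{1/2}\frac{\mu(P')}{\mu(P)}\Big\}\Big\}.
\]
It follows directly that
\begin{equation}\label{amp}
 \lambda(P')\ge N^{-1/4}\lambda(P),\qquad\sum_{P'\subseteq P}|P'|\,\lambda(P')^2\le2N^{-1/2}|P|\,\lambda(P)^2 .
\end{equation}
Moreover, $T_j:=\sum_{P\in\mathcal P_j}\mu(P)^2/\lambda(P)^2$ satisfies $T_{j+1}\le\eps_{j+1}^{-2}\sum_{P'\in\mathcal P_{j+1}}\mu(P')^2+N^{-1/2}T_j$. Hence $\sum_jT_j<\infty$.

Fix $\psi\in C_c^\infty(0,1)$ with $0\le\psi\le1$ which is not affine on $(\frac14,\frac34)$, and let $\psi_P$ be its affine transplant to $P$. The constants below depend only on $\psi$. We set
\[
 \sigma:=5+\sum_{j\ge0}\sum_{P\in\mathcal P_j}\pm\lambda(P)\psi_P .
\]
For $P\in\mathcal P_j$ with $j_l\le j<j_{l+1}$, we take the minus sign if the sum of the terms of generations $j_l,\dots,j-1$ is non-negative at the midpoint of $P$, and the plus sign otherwise.

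By the first inequality in \eqref{amp}, the oscillations on $P$ of the terms of generations less than $j$ add up to at most $CN^{-3/4}\lambda(P)$. For large $N$ this is at most $2^{-l}$. By induction, all partial sums over the generations $j_l,\dots,j$ are bounded by $2^{1-l}$. So the series converges uniformly, $\sigma$ is continuous, and $1\le\sigma\le9$. Outside $E$ the sum is locally finite, and hence smooth.

By the second inequality in \eqref{amp}, the terms of generations greater than $j$ have norm at most $CN^{-1/4}|P|^{1/2}\lambda(P)$ in $L^2(P)$. Up to an error of this size, $\sigma$ therefore equals a constant plus $\pm\lambda(P)\psi_P$ on $P$. If $J$ is the middle half of $P$ and $r\le|P|/4$, this gives
\[
 \beta(J)\ge(c-CN^{-1/4})\lambda(P),\qquad\osc(J,r)\le C\Big(\frac r{|P|}+N^{-1/4}\Big)\lambda(P).
\]
Choose first $N$ and then $K$ large. Then $J$ is allowed in \eqref{lower} for every $Q\in\D$ with $Q\subseteq P$ and $|Q|>|P|/N$, and so $\uc_K(Q)\ge c\lambda(P)^2$ for such $Q$. Consequently,
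\[
 \sum_{Q\in\D}\frac{\mu(Q)^2}{\uc_K(Q)}\le Ck\sum_{j\ge0}T_j<\infty .
\]
By Lemma~\ref{net}(ii) and Theorem~\ref{trans}, equation \eqref{sde} has no strong solution.
\end{proof}

\end{document}
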